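\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\lambda}
\newcommand{\ba}{\backslash}
\newcommand{\op}{\operatorname}

\begin{document}
\title{A universal upper bound for the spectral gap of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a geometrically finite hyperbolic manifold of dimension $d+1$ and infinite volume, with critical exponent $\delta>d/2$. Write its Lax--Phillips eigenvalues as $s_j(d-s_j)$. We prove that the spectral gap $\delta-s_1$ is at most $2$, in every dimension. More generally, $s_j$ exists and $s_j\ge\delta-2j$ whenever $\delta-2j>d/2$. The equality $s_1=\delta-2>d/2$ forces $\pi_1(\M)$ to be a lattice in a totally geodesic subspace, and it is attained by an orbifold. In finite volume, we show that every arithmetic hyperbolic manifold of large even dimension has $\la_1\le d-1+e^{-c_0d}$, far below the tempered bound $d^2/4$.
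\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma<\op{SO}^\circ(d+1,1)$ be a non-elementary geometrically finite group with critical exponent $\delta>d/2$, and let $\M=\Gamma\ba\bH^{d+1}$. We allow torsion, so $\M$ may be an orbifold. By the work of Patterson \cite{Pa}, Sullivan \cite{Su}, and Lax and Phillips \cite{LP}, the spectrum of the nonnegative Laplacian $\Delta$ below $d^2/4$ consists of finitely many eigenvalues
\[
\la_j=s_j(d-s_j),\qquad \delta=s_0>s_1\ge\dots\ge s_\ell>d/2,
\]
listed with multiplicity. We put $s_1=d/2$ if $\ell=0$.

The gap $\delta-s_1$ enters the error terms for orbit counting and for mixing of the geodesic and frame flows (\cite{LP}, \cite{MO}, \cite{EO}, \cite{KKS}), and much work has gone into bounding it from below. We ask how large it can be. The obvious bound is $\delta-d/2$, and in low dimensions nothing better holds. The Apollonian group has $\ell=0$ \cite{KKL}, and there are closed surfaces of large genus with $\la_1\to1/4$ \cite{HM}; see \cite{MT} and \cite{HPRT} for the corresponding questions in dimension three. One might therefore expect gaps of order $d$ in dimension $d+1$. Our main result is that in infinite volume the gap is bounded by an absolute constant.

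\begin{thm}\label{main}
If $\M$ has infinite volume, then
\[
\delta-s_1\le 2 .
\]
More generally, for every integer $j\ge1$ with $\delta-2j>d/2$, we have $\ell\ge j$ and
\[
s_j\ge\delta-2j .
\]
\end{thm}

The constant $2$ is optimal, and the case of equality is rigid.

\begin{thm}\label{rigid}
\begin{enumerate}
\item Suppose that $\M$ has infinite volume and $s_1=\delta-2>d/2$. Then $\Gamma$ preserves a totally geodesic subspace of dimension $\delta+1$ and acts on it with finite covolume. In particular, $\Gamma$ is not Zariski dense.
\item There is a geometrically finite $\Gamma<\op{SO}^\circ(10,1)$ of infinite covolume with $\delta=8$ and $s_1=6$.
\end{enumerate}
\end{thm}

\begin{Rmk}
\begin{enumerate}
\item Theorem \ref{main} has content for $d\ge5$. It shows that the analogue of Selberg's eigenvalue conjecture, $\ell=0$, fails for \emph{every} $\M$ of infinite volume with $\delta>d/2+2$. This includes all those whose limit set is a sphere packing of $\mathbb S^d$ with $d\ge7$, since there $\delta\ge d-1$.
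\item The mixing exponent in \cite{EO} is $\min\{\delta-s_1,1\}$. In infinite volume this is always at least half of the whole gap.
\item The group in Theorem \ref{rigid}(2) has torsion. We do not know whether a manifold attains the bound.
\end{enumerate}
\end{Rmk}

In finite volume the base eigenfunction is constant and the proof of Theorem \ref{main} does not apply. For the main known families, however, the gap is again bounded.

\begin{thm}\label{finite}
There are absolute constants $c_0>0$ and $d_0$ with the following property. Let $d\ge d_0$, and let $\M$ be either
\begin{enumerate}
\item an arithmetic hyperbolic orbifold of finite volume and even dimension $d+1$, or
\item a closed hyperbolic $(d+1)$-manifold containing a closed embedded totally geodesic hypersurface.
\end{enumerate}
Then $\la_1(\M)\le d-1+e^{-c_0d}$.
\end{thm}

\begin{cor}
In every sufficiently large even dimension $d+1$, no sequence of arithmetic hyperbolic manifolds, congruence or not, has $\la_1\to d^2/4$.
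\end{cor}

\begin{Rmk}
Burger, Li and Sarnak \cite{BLS} used totally geodesic hypersurfaces to show that $d-1$ lies in the closure of the spectra of the congruence covers. The point of (1) is that no passage to a cover is needed: the obstruction is present for every maximal lattice over every number field. The bound is essentially optimal, since Bergeron and Clozel \cite{BC} deduce $\la_1\ge d-1$ for congruence manifolds from Arthur's classification. Case (2) includes the non-arithmetic manifolds of \cite{GPS}. We prove no bound for an arbitrary closed hyperbolic manifold, and none for the \emph{new} eigenvalues of a cover.
\end{Rmk}

Theorem \ref{main} is a comparison with a lattice in a totally geodesic subspace, for which $\delta,\delta-2,\delta-4,\dots$ are the parameters of the eigenfunctions depending only on the distance to the subspace. We use test functions of the single variable $u=-\delta^{-1}\log\phi_0$, where $\phi_0$ is the base eigenfunction. Positivity of the Patterson--Sullivan measure bounds the Hessian of $u$ from above. Integrated over level sets, this bound gives two differential inequalities for the coefficients of a Sturm--Liouville problem, and an oscillation argument finishes the proof.

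Building test functions from the ground state goes back to Payne, P\'olya and Weinberger \cite{PPW}. Hessian formulas like that of Lemma \ref{hess} appear in the barycenter method \cite{BCG} and in the work of Nayatani \cite{Na}. We are not aware of their previous use to bound the Lax--Phillips gap.

\medskip
\noindent{\bf Organization.} Section \ref{prelim} collects facts about $\phi_0$. Section \ref{reduction} reduces the problem to one dimension, and Section \ref{proof} proves Theorem \ref{main} and Theorem \ref{rigid}(1). The extremal example is in Section \ref{example}. Section \ref{finitesec}, which is independent of the others, proves Theorem \ref{finite}.

\section{Preliminaries}\label{prelim}
Until the end of Section \ref{proof}, $\M$ has infinite volume. Equivalently,
\[
c:=d-\delta>0 .
\]
Note that $\la_0=c\delta$.

\subsection{The base eigenfunction.}
Let $\beta_\xi$ be the Busemann function of $\xi\in\partial\bH^{d+1}$ vanishing at a base point, and put $n_\xi=\nabla\beta_\xi$. Then $|n_\xi|=1$ and $\op{Hess}\beta_\xi=g-n_\xi\otimes n_\xi$, where $g$ is the metric. Let $\nu$ be the Patterson--Sullivan measure, whose support is the limit set $\Lambda$. The eigenfunction with eigenvalue $\la_0$ is
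\[
\phi_0(x)=\int_\Lambda e^{-\delta\beta_\xi(x)}\,d\nu(\xi),
\]
and it lies in $L^2(\M)$ \cite{Su}. We normalize $\nu$ so that $d\mu=\phi_0^2\,d\op{vol}$ is a probability measure on $\M$. Set
\[
u=-\delta^{-1}\log\phi_0,\qquad Y=|\nabla u|^2,\qquad t_0=\inf u\in[-\infty,\infty).
\]
The function $u$ is real analytic. It is unbounded above, because $\M$ has infinite volume. In particular its critical set and its level sets have measure zero.

For $x\in\bH^{d+1}$, let $\mathbb E_x$ denote expectation with respect to the probability measure $\phi_0(x)^{-1}e^{-\delta\beta_\xi(x)}d\nu(\xi)$. Differentiating under the integral gives
\begin{equation}\label{derivs}
\nabla u=\mathbb E_x n_\xi,\qquad
\op{Hess}u=\mathbb E_x\op{Hess}\beta_\xi-\delta\big(\mathbb E_x\,n_\xi\otimes n_\xi-\nabla u\otimes\nabla u\big).
\end{equation}
Thus $0\le Y\le1$, and $\op{Hess}u$ is bounded.

\subsection{The ground state transform.}
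Let $\op{div}_\mu X=\op{div}X-2\delta\langle\nabla u,X\rangle$ be the divergence with respect to $\mu$, and let $L=\op{div}_\mu\nabla$. Multiplication by $\phi_0$ conjugates $-L$ on $L^2(\mu)$ to $\Delta-\la_0$ on $L^2(\M)$. So the spectrum of $-L$ consists of the eigenvalues $\la_j-\la_0$ and a subset of $[(\delta-d/2)^2,\infty)$.

Since $\M$ is complete and $\mu$ is finite, $\int\op{div}_\mu X\,d\mu=0$ whenever $X$ and $\op{div}_\mu X$ are bounded. Norms and inner products below are those of $L^2(\mu)$.

\begin{lem}\label{agmon}
If $0<\alpha<\delta-d/2$, then $e^{\alpha u}\in L^2(\mu)$.
\end{lem}
\begin{proof}
This is Agmon's argument. Fix $\alpha<\alpha'<\delta-d/2$. The essential spectrum of $-L$ lies above $\alpha'^2$, so there are a compact set $K$ and a constant $C$ such that
\[
\alpha'^2\|f\|^2\le\|\nabla f\|^2+C\int_Kf^2\,d\mu\qquad\text{for all }f\in H^1(\mu).
\]
Apply this to $f=e^{\alpha\min(u,T)}$, which satisfies $|\nabla f|\le\alpha f$, and let $T\to\infty$.
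\end{proof}

\section{Reduction to one dimension}\label{reduction}
\subsection{Concavity.}
Let $\sigma(x)\ge0$ be the variance of $\xi\mapsto\langle n_\xi(x),\nabla u(x)\rangle$ under $\mathbb E_x$.

\begin{lem}\label{hess}
We have
\[
Lu=c-\delta Y,\qquad \langle\nabla Y,\nabla u\rangle=2Y(1-Y)-2(\delta+1)\sigma .
\]
\end{lem}
\begin{proof}
The trace of $\op{Hess}u$ in \eqref{derivs} is $d-\delta(1-Y)$, which gives the first formula. Since $\mathbb E_x\langle n_\xi,\nabla u\rangle^2=Y^2+\sigma$, we have $\op{Hess}u(\nabla u,\nabla u)=Y-Y^2-(\delta+1)\sigma$. This gives the second.
\end{proof}

For $k=0,1,2$, the image of $Y^k\mu$ under $u$ has a density $A_k\in L^1(\RR)$. We have $A_2\le A_1\le A_0$, and $A_1^2\le A_0A_2$ by the Cauchy--Schwarz inequality. Put
\[
U(t)=e^{2\delta t}A_2(t),\qquad V(t)=e^{2\delta t}A_1(t),\qquad y=U/V .
\]

\begin{prop}\label{ode}
The functions $U$ and $V$ are locally absolutely continuous on $\RR$. They vanish for $t\le t_0$ and are positive for $t>t_0$. Almost everywhere on $(t_0,\infty)$,
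\begin{equation}\label{UV}
U'\le(\delta-2)U+(c+2)V,\qquad V'\ge(\delta+c/y)V .
\end{equation}
The first inequality is an equality almost everywhere only if $\sigma\equiv0$. Moreover
\begin{equation}\label{yineq}
0<y\le1,\qquad y'\le2(1-y),\qquad \limsup_{t\to\infty}y(t)=1 .
\end{equation}
\end{prop}
\begin{proof}
For $h\in C_c^\infty(\RR)$, integrate $\op{div}_\mu(h(u)\nabla u)$ and $\op{div}_\mu(h(u)Y\nabla u)$. By Lemma \ref{hess} we obtain, as distributions,
\begin{equation}\label{A}
A_1'=cA_0-\delta A_1,\qquad A_2'=(c+2)A_1-(\delta+2)A_2-2(\delta+1)B,
\end{equation}
where $B\ge0$ is the density of the image of $\sigma\mu$. The right sides are integrable. This proves absolute continuity, the first inequality with its equality case, and the bound $UV'\ge\delta UV+cV^2$.

By \eqref{A}, $V$ is nondecreasing. It is not identically zero on any interval $(t_0,T)$, so it is positive on $(t_0,\infty)$. If $U(t_1)=0$ with $t_1>t_0$, the first inequality gives $U(t)\ll t-t_1$ just to the right of $t_1$. Then $V'\gg(t-t_1)^{-1}$, which is not integrable. So $U>0$ on $(t_0,\infty)$, and \eqref{UV} follows. Subtracting the logarithmic derivatives gives $y'\le2(1-y)$.

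Finally, suppose that $y\le y_\infty<1$ for all large $t$. Then \eqref{UV} gives $A_1(t)\gg e^{(c/y_\infty-\delta)t}$. But by Lemma \ref{agmon}, $e^{2\alpha t}A_1$ is integrable whenever $0<2\alpha<\delta-c$. Since $c>0$, this is a contradiction.
\end{proof}

\subsection{The quadratic form.}
Call a real function $\kappa\in H^1_{\rm loc}(\RR)$ \emph{admissible} if $\int(U\kappa'^2+V\kappa^2)\,dt<\infty$, and put
\[
\E_\la(\kappa)=\int_\RR(U\kappa'^2-\la V\kappa^2)\,dt .
\]
Since $U\le V$ and both are continuous, cutting off and mollifying shows that $C_c^\infty(\RR)$ is dense among admissible functions. Also $U\kappa\kappa'$ is integrable for admissible $\kappa$. Hence integration by parts, along suitable sequences, produces no boundary terms at $\pm\infty$.

\begin{prop}\label{form}
Let $\la_0<\la<d^2/4$.
\begin{enumerate}
\item If $\E_\la$ is negative definite on a $j$-dimensional space of admissible functions, then $\ell\ge j$ and $\la_j<\la$.
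\item There is $T_\la>t_0$ such that $\E_\la(\kappa)\ge0$ for all admissible $\kappa$ supported in $(-\infty,T_\la)$.
\end{enumerate}
\end{prop}
\begin{proof}
By density we may work with $\kappa\in C_c^\infty(\RR)$. Put $q=e^{\delta t}\kappa$, and let $F=\int_{-\infty}^uq(t)\,dt$. This function on $\M$ is bounded, as are $\nabla F=q(u)\nabla u$ and
\[
LF=(q'-\delta q)(u)\,Y+c\,q(u).
\]
So $F$ is in the domain of $L$. We have $\|\nabla F\|^2=\int V\kappa^2$ and
\[
\|LF\|^2=\int\Big((q'-\delta q)^2A_2+2cq(q'-\delta q)A_1+c^2q^2A_0\Big)dt .
\]
By \eqref{A}, the last term contributes $c\int(\delta q^2-2qq')A_1$. Therefore $\|LF\|^2=\int(U\kappa'^2-c\delta V\kappa^2)$, that is,
\begin{equation}\label{key}
\E_\la(\kappa)=\|LF\|^2-(\la-\la_0)\|\nabla F\|^2 .
\end{equation}

Suppose that $-L$ has fewer than $j$ eigenvalues in $(0,\la-\la_0)$. Then every $j$-dimensional space contains some $\kappa\ne0$ whose $F$ is orthogonal to the corresponding eigenfunctions. By the spectral theorem, \eqref{key} is nonnegative for this $\kappa$. This proves (1).

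Let $\psi_1,\dots,\psi_\ell$ be orthogonal eigenfunctions of $-L$ for the eigenvalues $\la_i-\la_0$, normalized by $\|\nabla\psi_i\|=1$. Then
\[
\|LF\|^2\ge(d^2/4-\la_0)\Big(\|\nabla F\|^2-\sum_i\langle\nabla F,\nabla\psi_i\rangle^2\Big).
\]
If $\kappa$ is supported in $(-\infty,T)$, the sum is at most $\|\nabla F\|^2\sum_i\int_{\{u<T\}}|\nabla\psi_i|^2d\mu$. These integrals tend to $0$ as $T\downarrow t_0$, which proves (2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
If $\delta\le d/2+2$, then $\delta-s_1\le2$ trivially. So fix $j\ge1$ with $\delta-2j>d/2$, and set
\[
\la_j^*=(\delta-2j)(c+2j).
\]
We must show that $\la_j\le\la_j^*$. By \eqref{UV}, a smooth function with $\kappa'\le0$ satisfies
\begin{equation}\label{sub}
(U\kappa')'+\la V\kappa\ \ge\ V\Big(y\big(\kappa''+(\delta-2)\kappa'\big)+(c+2)\kappa'+\la\kappa\Big)
\end{equation}
on $(t_0,\infty)$.

\subsection{The case $j=1$, and rigidity.}
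The function $\kappa=e^{(2-\delta)t}$ is admissible by Lemma \ref{agmon}. Integration by parts gives
\[
\E_{\la_1^*}(\kappa)=-(\delta-2)\int\big((\delta-2)U+(c+2)V-U'\big)\kappa^2\,dt\le0 .
\]
Hence $\E_\la(\kappa)<0$ for all $\la>\la_1^*$, and Proposition \ref{form} gives $\la_1\le\la_1^*$.

\begin{proof}[Proof of Theorem \ref{rigid}(1)]
If $\la_1=\la_1^*$, then $\E_{\la_1^*}(\kappa)=0$ by Proposition \ref{form}(1). So $\sigma\equiv0$ by Proposition \ref{ode}. Thus, for every $x$, the function $\xi\mapsto\langle n_\xi(x),\nabla u(x)\rangle$ is constant on $\Lambda$.

Let $\bH^k$ be the smallest totally geodesic subspace whose boundary contains $\Lambda$; it is $\Gamma$-invariant. For $x\in\bH^k$, the vector $\nabla u(x)$ is tangent to $\bH^k$ by \eqref{derivs}. If it were nonzero, $\Lambda$ would lie in a proper subsphere of $\partial\bH^k$. Hence $\phi_0$ is constant on $\bH^k$. Its restriction to $\bH^k$ is an eigenfunction with eigenvalue $\delta(k-1-\delta)$, so $\delta=k-1$. A geometrically finite group acting on $\bH^k$ with critical exponent $k-1$ has finite covolume.
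\end{proof}\subsection{The model eigenfunction.}
From now on $j\ge2$, so $\delta>4$. Consider the operator
\[
\mathcal DP=(z-1)\big(4zP''-2(\delta-4)P'\big)+2(c+2)zP'
\]
and the weight $w(z)=z^{1-\delta/2}(z-1)^{c/2}$ on $(1,\infty)$. We have $\mathcal DP=w^{-1}(4z(z-1)wP')'$. Since $4j<\delta-c$, polynomials of degree at most $j-1$ lie in $L^2(w\,dz)$, and $\mathcal D$ is symmetric on them. It also preserves the filtration by degree.

So the orthogonal polynomial of degree $j-1$ is an eigenfunction of $\mathcal D$, and it has simple zeros $1<z_1<\dots<z_{j-1}$. Write it as $P(z)=\prod_i(z_i-z)$. Comparing leading coefficients gives $\mathcal DP=-(\la_j^*-\la_1^*)P$.

Put $z=e^{2t}$, $\kappa_0(t)=z^{1-\delta/2}P(z)$ and $\hat y(t)=1-e^{-2t}$. Then
\begin{equation}\label{coef}
\kappa_0''+(\delta-2)\kappa_0'=z^{1-\delta/2}\big(4z^2P''-2(\delta-4)zP'\big),
\end{equation}
and the equation for $P$ becomes
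\begin{equation}\label{model}
\hat y\big(\kappa_0''+(\delta-2)\kappa_0'\big)+(c+2)\kappa_0'+\la_j^*\kappa_0=0\qquad(t\in\RR).
\end{equation}

Let $y_i=1-1/z_i\in(0,1)$. Then $\kappa_0'/\kappa_0=p(\hat y)$, where
\[
p(y)=2-\delta+\sum_{i=1}^{j-1}\frac{2(1-y_i)}{y-y_i}.
\]
Away from the poles, $p'<0$ and $(yp)'<0$. Also $p(1)=2j-\delta$. Since $\hat y'=2(1-\hat y)$, equation \eqref{model} says that
\begin{equation}\label{ricc}
2y(1-y)p'+yp^2+\big((\delta-2)y+c+2\big)p+\la_j^*=0 .
\end{equation}

\subsection{Two comparison lemmas.}
\begin{lem}\label{left}
Let $T>t_0$ satisfy $y(T)\ge y_1$. Then there is an admissible $\kappa$, positive on $(-\infty,T)$ and zero on $[T,\infty)$, with $\E_{\la_j^*}(\kappa)\le0$.
\end{lem}
\begin{proof}
Choose $\theta$ with $e^{2(T+\theta)}=z_1$. Let $\kappa(t)=\kappa_0(t+\theta)$ for $t\le T$, and $\kappa(t)=0$ for $t\ge T$. This function is admissible, since $\kappa$ and $\kappa'$ are $O(e^{(2-\delta)t})$ on $(-\infty,T)$.

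For $z<z_1$ we have $P>0$, $P'<0$ and $P''\ge0$. So $\kappa$ is decreasing, and \eqref{coef} is nonnegative. By \eqref{yineq}, $(1-y)e^{2t}$ is nondecreasing, and therefore $y(t)\ge\hat y(t+\theta)$ for $t_0<t\le T$. Now \eqref{sub} and \eqref{model} give $(U\kappa')'+\la_j^*V\kappa\ge0$ on $(-\infty,T)$. Multiply by $\kappa$ and integrate.
\end{proof}

\begin{lem}\label{middle}
Let $(a,b)\subset(t_0,\infty)$ be an interval on which $y$ avoids $y_1,\dots,y_{j-1}$. Let $\kappa>0$ solve $\kappa'=p(y(t))\kappa$ there. Then, almost everywhere on $(a,b)$,
\begin{equation}\label{barrier}
U\kappa'^2-\la_j^*V\kappa^2\le\big(Up(y)\kappa^2\big)' .
\end{equation}
If $a>t_0$ and $y(t)$ tends to some $y_i$ from above as $t\downarrow a$, then $\kappa(t)\to0$ as $t\downarrow a$. If $y(t)$ tends to some $y_i$ from below as $t\uparrow b<\infty$, then $\kappa(t)\to0$ as $t\uparrow b$.
\end{lem}
\begin{proof}
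Put $\Pi=Up(U/V)$. Its partial derivatives are $\partial_U\Pi=p+yp'<0$ and $\partial_V\Pi=-y^2p'>0$. These signs match the two inequalities in \eqref{UV}, so
\begin{align*}
\Pi'&\ge V\Big((p+yp')\big((\delta-2)y+c+2\big)-yp'(\delta y+c)\Big)\\
&=V\Big(\big((\delta-2)y+c+2\big)p+2y(1-y)p'\Big)=-Up^2-\la_j^*V,
\end{align*}
where the last step is \eqref{ricc}. Hence $(\Pi\kappa^2)'=(\Pi'+2Up^2)\kappa^2\ge U\kappa'^2-\la_j^*V\kappa^2$.

For the endpoints we use $y'\le2$. Near $a$ it gives $0<y-y_i\le2(t-a)$, so $p(y)\gg(t-a)^{-1}$. Near $b$ it gives $0<y_i-y\le2(b-t)$, so $-p(y)\gg(b-t)^{-1}$. In both cases $\log\kappa\to-\infty$.
\end{proof}

\subsection{Conclusion.}
Fix $s$ with $d/2<s<\delta-2j$, and put $\la=s(d-s)\in(\la_j^*,d^2/4)$. We construct $j$ admissible functions, each nonzero on $(t_0,\infty)$, which vanish outside pairwise disjoint open intervals and satisfy $\E_\la\le0$.

\emph{Crossing times.} For $t_0<T<T_\la$ we have $y(T)<y_1$. Otherwise Lemma \ref{left} would give a function with $\E_\la<0$, contrary to Proposition \ref{form}(2). On the other hand, $p(1)<-s$ and $\limsup y=1$. So there is a later time $b$ with
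\[
y(b)>y_{j-1},\qquad p(y(b))\le-s .
\]
By continuity there is $T_1<b$ with $y(T_1)=y_1$. There are also intervals $(a_i,b_i)\subset(T_1,b)$, for $1\le i\le j-2$, with $y(a_i)=y_i$, $y(b_i)=y_{i+1}$ and $y_i<y<y_{i+1}$ inside. Finally there is $a\in[T_1,b)$ with $y(a)=y_{j-1}$ and $y>y_{j-1}$ on $(a,b]$. These intervals are disjoint, because $y$ takes disjoint sets of values on them.

\emph{The first function} is given by Lemma \ref{left} with $T=T_1$.

\emph{The next $j-2$ functions} are those of Lemma \ref{middle} on the intervals $(a_i,b_i)$, extended by zero. We have $p(y)>0$ near $a_i$ and $p(y)<0$ near $b_i$. Integrating \eqref{barrier} over compact subintervals therefore shows that $\kappa'\in L^2$ and $\E_{\la_j^*}(\kappa)\le0$.

\emph{The last function} is that of Lemma \ref{middle} on $(a,b]$, continued by $\kappa(b)e^{-s(t-b)}$ for $t\ge b$ and by zero for $t\le a$. In the same way,
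\[
\int_a^b(U\kappa'^2-\la V\kappa^2)\,dt\le p(y(b))\,U(b)\kappa(b)^2 .
\]
The function is admissible by Lemma \ref{agmon}, as $\delta-s<\delta-d/2$. On $(b,\infty)$ the right side of \eqref{sub} equals $s(\delta-2-s)(1-y)V\kappa\ge0$, so
\[
\int_b^\infty(U\kappa'^2-\la V\kappa^2)\,dt\le s\,U(b)\kappa(b)^2 .
\]
The sum of the two bounds is at most $0$, by the choice of $b$.

For every $\la'\in(\la,d^2/4)$, the form $\E_{\la'}$ is negative definite on the span of these $j$ functions. Proposition \ref{form} gives $\ell\ge j$ and $\la_j\le\la$. Letting $s\uparrow\delta-2j$ proves Theorem \ref{main}.\qed

\section{An extremal example}\label{example}
Write $\bH^9=\{(x,h):x\in\RR^8,\ h>0\}$, and let $E_8\subset\RR^8$ be the even unimodular lattice. Let $\Gamma_0$ be the group of automorphisms of the even unimodular lattice of signature $(9,1)$ that preserve $\bH^9$. It is the reflection group of a simplex of finite volume with one cusp \cite[Chapter 27]{CS}. It contains the translations by $E_8$, the Weyl group of $E_8$, and the reflection in the hemisphere $|x|^2+h^2=2$.

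The covering radius of $E_8$ is $1$. So every orbit of $\Gamma_0$ meets the region
\begin{equation}\label{region}
x\in\text{the Voronoi cell of }E_8,\qquad h^2\ge2-|x|^2\ge1 .
\end{equation}

\begin{prop}\label{e10}
The orbifold $\Gamma_0\ba\bH^9$ has no $L^2$-eigenvalue $s(8-s)$ with $6<s<8$.
\end{prop}
\begin{proof}
\emph{Residual spectrum.} Let $r(n)$ be the number of $\xi\in E_8/nE_8$ with $|\xi|^2/2\equiv0$ mod $n$. Then $\sum r(n)n^{-s}=\zeta(s-7)\zeta(s-4)/\zeta(s-3)$. Summing over primitive isotropic vectors, we find that the constant term of the Eisenstein series is
\[
h^s+2^s\pi^4\,\frac{\Gamma(s-4)}{\Gamma(s)}\,\frac{\zeta(s-7)\zeta(s-4)}{\zeta(s)\zeta(s-3)}\,h^{8-s}.
\]
This has no pole in $(6,8)$. So it remains to exclude cusp forms.

\emph{Cusp forms.} Let $f$ be a cusp form with $6<s<8$ and $\max|f|=1$. Its Fourier coefficient at $\xi\in E_8\setminus\{0\}$ is a multiple of $h^4K_{s-4}(2\pi|\xi|h)$. For $z>z'$, the ratio $K_\gamma(z)/K_\gamma(z')$ decreases in $\gamma\ge0$. Also $z^4K_{3/2}(z)$ is proportional to $\omega(z)=z^{5/2}(1+z)e^{-z}$. So if $|\xi|^2=2m$ and $h\ge1$, the coefficient at height $h$ is at most
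\[
\rho_m(h)=\omega\big(2\pi\sqrt{2m}\,h\big)\big/\omega\big(2\pi\sqrt{2m}\cdot\tfrac38\big)
\]
times the coefficient at height $3/8$, in absolute value. The function $\rho_m$ decreases for $h\ge1$.

There are $240\sigma_3(m)$ vectors with $|\xi|^2=2m$. The coefficients at the $240$ roots are all equal, by Weyl invariance. Put $S(x)=\sum_{|\xi|^2=2}\cos2\pi\langle\xi,x\rangle$. Parseval's identity at height $3/8$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{cusp}
|f(x,h)|^2\le\rho_1(h)^2\,\frac{S(x)^2}{240}+\sum_{m\ge2}240\sigma_3(m)\rho_m(1)^2\qquad(h\ge1).
\end{equation}
The terms with $m=2,3,4$ are less than $0.25$, $0.03$ and $0.004$. The remaining terms total less than $0.002$, since $\rho_m(1)\le31e^{-5.55\sqrt m}$. So the sum is less than $0.3$. We also have
\[
\rho_1(1)^2<0.011,\qquad 240\,\rho_1(2/\sqrt3)^2<0.44 .
\]

Let $(x,h)$ lie in \eqref{region}, and put $n=|x|^2$. If $n\le2/3$, then $h\ge2/\sqrt3$, and \eqref{cusp} is less than $0.74$.

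Suppose that $n>2/3$. For a root $\xi$ put $v=\langle\xi,x\rangle^2\in[0,1]$. The roots form a spherical $7$-design, so
\[
\sum v=60n,\qquad\sum v^2=36n^2,\qquad\sum v^3=30n^3 .
\]
By concavity of the logarithm, $\prod_{k\ge2}(1-v/k^2)\ge2^{-v}$. The product formula for the sine then gives
\[
1-\cos2\pi\sqrt v\ \ge\ 2\pi^2v(1-v)^24^{-v}\ \ge\ v(1-v)(10-13v).
\]
For the last step, the convex function $2\pi^2(1-v)4^{-v}$ lies above its tangent at $v=0.6$, and this tangent lies above $10-13v$. Hence
\[
240-S(x)\ge600n-828n^2+390n^3\ge147,
\]
the cubic being increasing. In the other direction, the $112$ roots of a subsystem $D_8$ contribute $4\sum_{i<k}\cos2\pi x_i\cos2\pi x_k\ge-16$. Averaging over the Weyl group gives $S(x)\ge-35$. So $|S(x)|\le93$, and \eqref{cusp} is less than $0.4+0.3$.

Thus $|f|^2<0.74$ on \eqref{region}, which contradicts $\max|f|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}(2)]
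Write $\bH^{10}=\RR\times\bH^9$ with the metric $dr^2+\cosh^2r\,g_{\bH^9}$. Let $\Gamma\simeq\Gamma_0$ act by $\gamma(r,z)=(\det(\gamma)r,\gamma z)$, where $\det(\gamma)=\pm1$ is the orientation character. Then $\Gamma<\op{SO}^\circ(10,1)$ is geometrically finite, of infinite covolume, with $d=9$ and $\delta=8$.

Now separate variables. An eigenvalue $s'(8-s')$ on the cross-section, with $s'>4$, produces exactly the parameters $s'-i>9/2$ with $i=0,1,2,\dots$. The corresponding radial factor is $\cosh^{-s'}r$ times a polynomial in $\sinh r$ of degree and parity $i$. Spectrum in $[16,\infty)$ on the cross-section produces nothing below $81/4$.

Functions odd in $r$ correspond to the Dirichlet problem on the simplex, whose spectrum lies in $[16,\infty)$. Functions even in $r$ correspond to $\Gamma_0\ba\bH^9$. There the constant function gives $s=8$ and $s=6$. By Proposition \ref{e10}, every other eigenfunction gives $s\le6$. Hence $s_1=6$.
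\end{proof}

\section{Proof of Theorem \ref{finite}}\label{finitesec}
In this section $\M=\Gamma\ba\bH^{d+1}$ has finite volume. We write $c_1$ for positive absolute constants, which may change from line to line.

\subsection{Sparse hypersurfaces.}
Let $\mathcal H$ be a nonempty, locally finite, $\Gamma$-invariant family of hyperplanes. Let $\vartheta(\mathcal H)$ be the mean over $x\in\M$ of the number of $H\in\mathcal H$ with $\op{dist}(x,H)\le1/2$.

\begin{lem}\label{sparse}
If $\vartheta(\mathcal H)<1$, then $\la_1(\M)\le(d-1)\big(1+O(e^{-c_1d})\big)/(1-\vartheta(\mathcal H))$ for all large $d$.
\end{lem}
\begin{proof}
By unfolding, there is $A\in(0,\infty)$ such that for all $h\ge0$,
\begin{equation}\label{unfold}
\int_\M\sum_{H}h(\op{dist}(x,H))\,dx=A\int_0^\infty h(r)\cosh^dr\,dr .
\end{equation}
In $L^2(\cosh^dr\,dr)$, the function $\psi_0=\cosh^{1-d}r$ is an eigenfunction of the radial Laplacian with eigenvalue $d-1$, and $\|\psi_0\|^2\gg d^{-1/2}$. Let $\psi=\max\{\psi_0-\psi_0(1/2),0\}$. Then $|\psi'|\le|\psi_0'|$ and $\|\psi_0-\psi\|^2\ll\cosh(1/2)^{-d}$. So the Rayleigh quotient of $\psi$ is at most $(d-1)(1+O(e^{-c_1d}))$.

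Put $\Psi(x)=\big(\sum_H\psi(\op{dist}(x,H))^2\big)^{1/2}$. By the Cauchy--Schwarz inequality, $|\nabla\Psi|^2\le\sum_H\psi'(\op{dist}(x,H))^2$. By \eqref{unfold}, the Rayleigh quotient of $\Psi$ is then at most that of $\psi$. The support of $\Psi$ has relative volume at most $\vartheta(\mathcal H)$. So subtracting the mean of $\Psi$ leaves at least $(1-\vartheta(\mathcal H))\|\Psi\|^2$ of its squared norm. The min-max principle finishes the proof.
\end{proof}

It therefore suffices to find $\mathcal H$ with $\vartheta(\mathcal H)\ll e^{-c_1d}$.

\subsection{Embedded hypersurfaces.}
In case (2), let $\mathcal H$ consist of the lifts of the hypersurface $\Sigma$. They are pairwise at positive distance, and $A=2\op{area}(\Sigma)$. We use Basmajian's decomposition \cite{Ba}. Put $R=4/5$, so that $\sinh R<1$.

Let $C$ be a component of the complement of $\bigcup\mathcal H$, and let $H,H'$ be two of its boundary hyperplanes, at distance $l$. Consider the inward normal ray from a point of $H$ at distance $\rho$ from the common perpendicular. It meets $H'$ at the time $r$ given by $\tanh r=\tanh l\cosh\rho$, provided this number is less than $1$.

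So the rays meeting $H'$ start in a ball of $H$, and the balls for different $H'$ are disjoint. The rays meeting $H'$ by time $R$ start in a concentric ball. Its relative volume is at most $(\tanh R)^{d-1}\le1/2$, as one sees by using $\cosh\rho$ as the radial variable. Hence at least half of the normal segments to $\Sigma$ of length $R$, in measure, do not return to $\Sigma$.

Suppose that $x\in C$ is at distances $r_1,r_2<R$ from two boundary hyperplanes of $C$, and that the directions to them make an angle $\alpha$. Since these hyperplanes bound disjoint half-spaces,
\[
\cosh r_1\cosh r_2\cos\alpha\le\sinh r_1\sinh r_2-1<0 .
\]
At most $d+2$ vectors in $\RR^{d+1}$ make pairwise obtuse angles. So each point lies on at most $d+2$ of the non-returning segments, and
\[
\tfrac12A\int_0^{R}\cosh^dr\,dr\le(d+2)\op{vol}(\M).
\]
With \eqref{unfold} this gives $\vartheta(\mathcal H)\ll e^{-c_1d}$, which proves case (2).

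\subsection{Arithmetic lattices.}
In case (1) the number $N=d+2$ is odd, and we assume $N\ge13$. By the classification of arithmetic lattices, $\Gamma$ comes from a quadratic space $(W,Q)$ of dimension $N$ over a totally real field $k$. The signature is $(N-1,1)$ at one real place and $(N,0)$ at the others. Since $\op{SO}(W)$ is adjoint, $\Gamma\subset\op{SO}(W)(k)$ \cite[Proposition 1.2]{BP}. Write $Q(x)=B(x,x)$. Let $m$ be the degree of $k$ and $D$ its discriminant.

\emph{Step 1: an invariant lattice.} Choose a lattice $L$ that is maximal among the $\Gamma$-invariant lattices on which $B$ is integral. At a finite place $v$ with uniformizer $\pi$, the dual lattice satisfies $\pi L_v^\#\subset L_v$. Indeed, if $e\ge2$ were minimal with $\pi^eL_v^\#\subset L_v$, then $L_v+\pi^{e-1}L_v^\#$ would be a larger invariant integral lattice.

So $L_v$ is the orthogonal sum of a unimodular and a $\pi$-modular lattice. If the second has the larger rank, replace $L_v$ by $\pi L_v^\#$. We obtain a $\Gamma$-invariant lattice $L$ and an ideal $\mathfrak a$ with $B(L,L)\subset\mathfrak a$, such that each $L_v$ has an $\mathfrak a_v$-modular orthogonal summand of rank at least $N/2$. This summand splits off a hyperbolic plane \cite[92:1, 93:18]{OM}. Hence $Q(L_v)\supset2\mathfrak a_v$.

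\emph{Step 2: a small value of $Q$.} Let $a\in2\mathfrak a$ be totally positive of minimal norm. No nonzero $b\in2\mathfrak a$ satisfies $|b_v|<a_v$ at all real places. Otherwise $a\pm b$ would both be totally positive, with $\op{Nm}(a+b)\op{Nm}(a-b)<\op{Nm}(a)^2$. Minkowski's theorem now gives Chalk's bound \cite{Ch}:
\begin{equation}\label{chalk}
\op{Nm}(a)\le2^mD^{1/2}\op{Nm}(\mathfrak a).
\end{equation}
Let $\mathcal H=\{x^\perp:x\in L,\ Q(x)=a\}$. This family is $\Gamma$-invariant and locally finite.

\emph{Step 3: Siegel's formula.} Let $\Gamma_L$ be the stabilizer of $L$ in $\op{Spin}(W)(k)$. Let $\Phi$ be bounded, measurable and compactly supported on the quadric $\{Q=a\}\subset W\otimes_{\mathbb Q}\RR$. We use Siegel's formula for a single indefinite class (\cite{Kn}, \cite{We}). It says that the mean of $\sum_{x\in L,\,Q(x)=a}\Phi(g^{-1}x)$ over $g\in\Gamma_L\ba\op{Spin}(W\otimes_{\mathbb Q}\RR)$ equals
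\begin{equation}\label{siegel}
\frac{\op{covol}(\mathfrak a)}{\op{covol}(L)}\ \prod_{v<\infty}\alpha_v\ \int_{Q=a}\Phi\,\frac{dx}{dQ}.
\end{equation}
Here $\alpha_v$ is the density at $a$ of the image under $Q$ of the Haar measure of $L_v$, with $L_v$ and $\mathfrak a_v$ of volume $1$. The $\alpha_v$ are positive by Step 1, and their product converges. In particular $\mathcal H$ is nonempty.

To bound $\alpha_v$, scale $Q$ so that $\mathfrak a_v=\mathcal O_v$, and let $\chi$ be an additive character of conductor $\mathcal O_v$. For $\tau\in k_v$,
\[
\Big|\int_{L_v}\chi(\tau Q(x))\,dx\Big|^2\le\op{vol}\{x\in L_v:2\tau B(x,L_v)\subset\mathcal O_v\}\le\min\{1,|2\tau|_v^{-N/2}\}.
\]
Let $q_v$ be the size of the residue field. By Fourier inversion,
\[
\alpha_v\le\int_{k_v}\min\{1,|2\tau|_v^{-N/4}\}\,d\tau\le|2|_v^{-1}(1-q_v^{-2})^{-1}.
\]
Hence $\prod\alpha_v\le2^m\zeta_k(2)\le4^m$.

Use coordinates in which $Q=\sum\pm x_i^2$ at each real place. Then
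\[
\op{covol}(\mathfrak a)=D^{1/2}\op{Nm}(\mathfrak a),\qquad \op{covol}(L)\ge D^{N/2}\op{Nm}(\mathfrak a)^{N/2}.
\]
Let $\Phi$ be the indicator function of those $x$ for which $x^\perp$ passes within $1/2$ of the base point. Write $|\mathbb S^n|$ for the volume of the unit $n$-sphere. In polar coordinates,
\[
\int_{Q=a}\Phi\,\frac{dx}{dQ}\le\op{Nm}(a)^{N/2-1}\,|\mathbb S^{N-1}|^{m-1}\,|\mathbb S^{N-2}|\cosh(1/2)^{N-2}.
\]
The image of $\Gamma_L$ is commensurable with $\Gamma$, so \eqref{siegel} is an upper bound for $\vartheta(\mathcal H)$. Inserting \eqref{chalk}, the powers of $\op{Nm}(\mathfrak a)$ cancel, and we obtain
\[
\vartheta(\mathcal H)\le D^{-N/4}\big(2^{N/2+1}|\mathbb S^{N-1}|\big)^{m-1}\,2^{N/2+1}|\mathbb S^{N-2}|\cosh(1/2)^{N-2}.
\]
We have $D\ge1$ and $|\mathbb S^{N-1}|\le(C/N)^{N/2}$ with $C$ absolute. So for $N$ larger than an absolute constant, $\vartheta(\mathcal H)\le e^{-N}$, whatever the field and the lattice. Lemma \ref{sparse} completes the proof of Theorem \ref{finite}.\qed

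\end{document}
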